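\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\vr}{\varrho}
\newcommand{\w}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Isospectral deformations of planar domains\\ by subwavelength resonators}
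\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct continuous families of pairwise non-congruent, bounded, simply connected planar domains whose Neumann Laplacians have compact resolvent and exactly the same spectrum. Their boundaries are rectifiable Jordan curves of class $C^\infty$ except at one point. More generally, we prove that every smooth one-parameter family of planar domains becomes isospectral after a modification inside an arbitrarily small disc. The whole spectrum can be prescribed: it may be any sufficiently dense sequence that increases strictly from zero to infinity. The modification consists of subwavelength resonators, which act on the domain as a small impedance with poles at their resonant frequencies. Away from the poles, this impedance lets us separate the eigenvalues and control them independently. At a pole, it lets a mode of the domain exchange places with a mode of a resonator while both eigenvalues stay fixed.
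\end{abstract}

\section{Introduction}
The question of how much of a planar domain is determined by the spectrum of its Laplacian has been studied intensively since the article of Kac \cite{Kac}. Gordon, Webb and Wolpert \cite{GWW} found two non-congruent polygons with the same Dirichlet and Neumann spectra, and further pairs were given in \cite{BCDS}. These examples come from finite groups and produce finitely many domains with a given spectrum. A long-standing question is whether a Euclidean domain can be \emph{deformed} without changing its spectrum; see the survey \cite{Zel}. Such deformations exist for Riemannian metrics on some closed manifolds \cite{GW} and on balls of high dimension \cite{Gor}. For planar domains, the known results point towards rigidity. Dirichlet isospectral sets of smooth domains are compact \cite{OPS}, and Sarnak \cite{Sar} conjectured that they are finite. Symmetric convex domains close to a disc admit no non-trivial symmetric isospectral deformation \cite{DKW}, and ellipses of small eccentricity are determined among smooth domains by either spectrum \cite{HZ}. To our knowledge, no non-trivial isospectral deformation of a Jordan domain with discrete spectrum has been found, for either boundary condition and with any boundary regularity.

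A related question asks which sequences are spectra. Colin de Verdi\`ere \cite{CdV} showed that finitely many simple Neumann eigenvalues of a planar domain can be prescribed. Hempel, Seco and Simon \cite{HSS} prescribed the essential spectrum by means of rooms and passages, and Hempel, Kriecherbauer and Plankensteiner \cite{HKP} prescribed a bounded part of the discrete spectrum. These constructions leave the high-frequency eigenvalues uncontrolled. The difficulty is that every piece added to a domain brings infinitely many modes of its own.

Our approach is borrowed from the theory of metasurfaces. Ammari, Li and Zou \cite{ALZ} showed that a thin layer of subwavelength resonators on a reflecting plane acts as an impedance boundary condition. Its coefficient has the form
\[
\frac{\text{size of the resonators}}{\text{distance from the frequency to the resonances}},
\]
so that a geometrically negligible structure can be significant in a narrow frequency range. In this work, we use this mechanism to act on the eigenvalues of a bounded domain one at a time. Our resonators are rooms with narrow passages, whose leading-order behavior is well known \cite{AHH,CK,Sch}. We also use Colin de Verdi\`ere's idea of turning approximate spectra into exact ones by transversality, and the codimension two argument for multiple eigenvalues in the form given by Teytel \cite{Tey}. The main new step is an exchange at resonance, which carries a moving eigenvalue of the domain through a fixed grid of resonator frequencies without changing the spectrum.

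The main result is Theorem \ref{thm:main}. Given a smooth family of planar domains $\Omega_t$, $0\le t\le1$, and a sufficiently dense sequence $0=\mu_0<\mu_1<\cdots\to\infty$, it provides a continuous family $D_t$ which agrees with $\Omega_t$ outside a small disc and whose Neumann eigenvalues satisfy
\[
\la_j(D_t)=\mu_j\qquad\text{for all } j\ge0 \text{ and all } t\in[0,1].
\]
This answers the deformation question affirmatively for the Neumann problem on rectifiable Jordan domains, and it extends the prescription of finitely many eigenvalues to entire spectra. Each $\p D_t$ has one exceptional point, where the resonators accumulate. We do not settle the question for boundaries that are smooth or Lipschitz everywhere, nor for the Dirichlet condition.

In Section \ref{sec:setup} we formulate the problem and collect some facts from perturbation theory. Section \ref{sec:res} introduces the resonators and derives an effective matrix, with error estimates that remain valid at resonance. Section \ref{sec:main} contains the construction and the main theorem, and Section \ref{sec:end} discusses its scope.

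\section{Problem formulation and preliminaries}\label{sec:setup}
All functions are real-valued unless stated otherwise. For a bounded connected open set $D\subset\R^2$, we write $(f,g)=\int_Dfg$ and $\E(f,g)=\int_D\nabla f\cdot\nabla g$, and we set
\begin{equation}\label{eq:minmax}
\la_j(D)=\inf_{\substack{V\subset H^1(D)\\ \dim V=j+1}}\ \max_{f\in V\setminus\{0\}}\frac{\E(f,f)}{(f,f)},\qquad j\ge0.
\end{equation}
The Neumann Laplacian has compact resolvent if and only if $\la_j(D)\to\infty$. In that case these numbers are its eigenvalues, counted with multiplicity.

Let $\Omega_t$, $t\in[0,1]$, be a smooth family of bounded connected $C^\infty$ domains. We mark a point of the outer boundary of $\Omega_t$, depending smoothly on $t$, and allow modifications only in the disc of radius $\delta$ about this point. By rigid motions we move the point to the origin and make the tangent there horizontal. We then flatten the boundary in a much smaller disc, which changes the perimeter arbitrarily little. Hence we may assume that, for some $0<\theta_0<\delta/3$, each $\Omega_t$ coincides with $\{y<0\}$ in the disc of radius $3\theta_0$ about the origin. We parametrize the outer boundary by a smooth family of embeddings $\ga^0(t,\cdot)$ of $\T=\R/2\pi\mathbb Z$ such that
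\[
\ga^0(t,\theta)=(\theta,0)\qquad\text{for }\theta\in J:=(-\theta_0,\theta_0).
\]
The other boundary components, if any, are never modified.

Let $\X$ be the set of maps $\ga:[0,1]\times\T\to\R^2$ such that $\ga=\ga^0$ for $\theta\notin J$ and $t\mapsto\ga(t):=\ga(t,\cdot)$ is continuous with values in $W^{1,1}(\T)\cap C^\infty(\T\setminus\{0\})$. We fix a complete metric on $\X$ which induces convergence in these two spaces, uniformly in $t$. This convergence implies uniform convergence. We call $\ga\in\X$ a \emph{path} if
\begin{enumerate}[(a)]
\item each $\ga(t)$ is a smooth embedding, and $t\mapsto\ga(t)$ is continuous in $C^\infty(\T)$;
\item $|\ga(t,\theta)|<2\theta_0$ for $\theta\in J$, and $\ga=\ga^0$ for $\theta$ in a neighborhood of $0$ independent of $t$.
\end{enumerate}
The domain with outer boundary $\ga(t)$ and the same holes as $\Omega_t$ agrees with $\Omega_t$ outside the disc of radius $2\theta_0$, and with $\{y<0\}$ near the origin. We denote its eigenvalues by $\la_j(\ga(t))$. Approximation of paths always refers to the metric of $\X$.

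We next recall some standard perturbation theory \cite{Kato,Henry}. Let a smooth domain depend smoothly on finitely many parameters. A finite group of eigenvalues which is separated from the rest of the spectrum has a spectral subspace with a locally smooth orthonormal frame, after pulling back to a fixed domain. Let $B$ be the matrix of $-\Delta$ in such a frame. If $\varphi,\psi$ are eigenfunctions with the same eigenvalue $z$ and with coordinate vectors $v,v'$, then Hadamard's formula reads
\begin{equation}\label{eq:had}
v^T(dB)v'=\Hh[\varphi,\psi]:=\int_{\p D}(\p_\tau\varphi\,\p_\tau\psi-z\varphi\psi)\,V_n\,d\sigma .
\end{equation}
Here $\p_\tau$ is the tangential derivative and $V_n$ is the normal velocity, so that $\Hh[\varphi,\psi]$ is a covector on the parameter space. In particular, $d\la_j=\Hh[u_j,u_j]$ for a simple eigenvalue with normalized eigenfunction $u_j$. We also note that the trace of an eigenfunction on an open straight segment of the boundary is real-analytic, by even reflection. It is not identically zero, by uniqueness for the Cauchy problem.

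\begin{lemma}\label{lem:ift}
Let $W$ be a closed ball about $0$ in $\R^k$. Let $F:[0,1]\times W\to\R^n$ and $\p_bF$ be continuous, and let $\p_bF(t,0)$ be onto for all $t$. Suppose that $\w F$ has the same regularity, that $f:[0,1]\to\R^n$ is continuous, and that $\w F-F$, $\p_b(\w F-F)$ and $f-F(\cdot,0)$ are uniformly small. Then $\w F(t,b(t))=f(t)$ has a continuous solution along which $\p_b\w F$ is onto, and $\sup|b|$ tends to zero with these three differences.
\end{lemma}
\begin{proof}
Let $R(t)$ be a continuous right inverse of $\p_bF(t,0)$. The map $v\mapsto v-\w F(t,R(t)v)+f(t)$ is a contraction of a small ball, uniformly in $t$. Take $b(t)=R(t)v(t)$, where $v(t)$ is its fixed point.
\end{proof}

We say that a path is \emph{$n$-regular} if, for every $t$, the eigenvalues $\la_1,\dots,\la_n$ are simple and the functions $q_j=(\p_\tau u_j)^2-\la_ju_j^2$, $1\le j\le n$, are linearly independent on the arc $\ga(t,J)$. It is \emph{pinned at} a set $X=\{x_1<\dots<x_n\}\subset(0,\infty)$ if it is $n$-regular and $\la_j(\ga(t))=x_j$ for all $t$ and $1\le j\le n$. Every path is pinned at the empty set.

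\begin{lemma}\label{lem:tune}
Let $\ga$ be $n$-regular. There are smooth maps $h_1,\dots,h_n:[0,1]\times\T\to\R^2$, vanishing for $\theta$ outside a compact subset of $J\setminus\{0\}$, such that
\begin{equation}\label{eq:tune}
a\longmapsto\ell=\big(\la_j(\ga(t)+a\cdot h(t))\big)_{j=1}^n
\end{equation}
is a diffeomorphism near $a=0$, uniformly in $t$. Moreover, $\ga$ can be approximated in $C([0,1];C^\infty(\T))$ by $n$-regular paths that are smooth in $t$, without changing those of $\la_1,\dots,\la_n$ which are constant.
\end{lemma}
\begin{proof}
By compactness, there is $0\le\zeta\in C_c^\infty(J\setminus\{0\})$ such that the matrix $(\int\zeta q_jq_k\,d\sigma)$ is invertible for all $t$. Let $h_k$ be $\zeta q_k$ times the outer normal, mollified in $t$. The first claim follows from \eqref{eq:had}. For the second, we mollify $\ga-\ga^0$ in $t$. We then restore the constant eigenvalues by Lemma \ref{lem:ift}, leaving the remaining ones among the first $n$ unchanged. The correction is smooth in $t$ by the implicit function theorem.
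\end{proof}

For an open set $\Oo\subset\X$ and $\La>0$, we define
\begin{equation}\label{eq:F}
\F(\Oo,\La)=\big\{X:\ \text{some path }\ga\in\Oo\text{ is pinned at }X\text{ and }\min_t\la_{|X|+1}(\ga(t))>\La\big\}.
\end{equation}
We regard sets of cardinality $n$ as increasing vectors in $\R^n$, and take the disjoint union over $n$. By Lemma \ref{lem:tune}, the set $\F(\Oo,\La)$ is open. Finally, $x\lesssim y$ means $x\le Cy$ with a constant independent of the sizes of the resonators under consideration.

\section{Subwavelength resonator techniques}\label{sec:res}
In this section we describe the effect of finitely many small resonators on a bounded part of the spectrum. Since we aim at exact identities, we need to control derivatives with respect to the parameters as well.

\subsection{Resonators and basic properties}\label{sec:geom}
Fix a smooth Jordan domain $K\subset(-1,1)\times(1,3)$ of area one whose boundary contains $[-\frac14,\frac14]\times\{1\}$, and which coincides with $\{y>1\}$ near $(0,1)$. For small $w>0$, we join this \emph{room} to $\{y<0\}$ by the straight passage $\{|x|<w/2,\ 0\le y\le1\}$. We round the four corners by adding fillets of one fixed smooth shape, dilated by the factor $w$ about $(0,0)$ or $(0,1)$. The fillets are chosen so that the horizontal sections of the rounded passage are intervals of length at most $2w$. Their area is $O(w^2)$. Let $R_w$ be the union of the room and the rounded passage. The resonator of size $r>0$, frequency $\nu>0$ and position $p$ is
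\[
R(r,\nu,p)=(p,0)+rR_{\nu r^2}.
\]
Its room has area $r^2$. Its straight passage has length $r$ and width $\nu r^3$, its fillets have area $O(r^6)$, and its perimeter is $O(r)$.

The Poincar\'e inequality holds on $R_w$ uniformly in $w$. Indeed, if $f$ has mean zero on $K$, its $L^2$ norm is bounded by $C\|\nabla f\|$ first on $K$, then on the straight passage by integration along vertical lines, and then on the fillets by integration along horizontal lines. Therefore
\begin{equation}\label{eq:poinc}
\la_1\big(R(r,\nu,p)\cap\{y>0\}\big)\gtrsim r^{-2}.
\end{equation}

Let $D(a)$ be a smooth family of smooth domains, with $a$ in an open subset of a Euclidean space. A \emph{configuration} $(a,r,\nu,p)$ consists of $a$ and of $m$ triples $(r_i,\nu_i,p_i)$ with small $r_i\ge0$. We require that the closed discs with centers $(p_i,0)$ and radii $10r_i$ be disjoint, and that all nearby domains of the family coincide with $\{y<0\}$ near these discs. The associated smooth domain is
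\[
D(a,r,\nu,p)=D(a)\cup\bigcup_{r_i>0}R(r_i,\nu_i,p_i).
\]
The \emph{tuning variables} are $a$, $\nu$ and $s\in\R^m$, where $s$ acts by $r_i\mapsto e^{s_i}r_i$.

We shall use the following uniformity. When the tuning variables range over a small cube of fixed size, the domains are images of the central one under diffeomorphisms $\Phi$ such that
\begin{equation}\label{eq:unif}
\Phi,\ \Phi^{-1}\text{ and all tuning derivatives of }\Phi\text{ are bounded in }W^{1,\infty},\text{ uniformly in }r.
\end{equation}
For $a$, we take diffeomorphisms equal to the identity near the resonators. To change $w$, we use, in the coordinates of $R_w$, the flow of the field $\zeta(x,y)\,(x,\eta(y))$. Here $\zeta$ is a fixed cut-off equal to one near $\{0\}\times[0,1]$ and supported close to this segment, while $\eta(y)=y$ near $0$ and $\eta(y)=y-1$ near $1$. At time $s$ this flow maps $R_w$ onto $R_{e^sw}$. To change $r_i$ at fixed $w$, we use the flow of the radial field about $(p_i,0)$, cut off between the radii $5r_i$ and $10r_i$. Both fields are fixed smooth fields rescaled by $r_i$, which gives \eqref{eq:unif}. These maps preserve the decomposition into $D(a)$, passages and rooms.

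By \eqref{eq:unif}, the pull-backs of $\E$ and $(\cdot,\cdot)$ have uniformly bounded tuning derivatives of every order, as forms on $H^1$. By the contour integral formula, the same holds for the spectral projection, as an operator on $H^1$, of any bounded group of eigenvalues that is uniformly separated from the rest of the spectrum.

\subsection{The effective matrix and its asymptotics}
Fix a configuration $(a^0,0,\nu^0,p^0)$ and a number $\La>\max_i\nu_i^0$ which is not an eigenvalue of $D(a^0)$. For $a$ near $a^0$, let $u_0,\dots,u_N$ be a smooth orthonormal frame of the spectral subspace of $D(a)$ for $[0,\La]$. Let $A$ be the matrix of $-\Delta$ in this frame, and put $U_i=(u_k(p_i,0))_{k=0}^N$.

\begin{proposition}\label{prop:eff}
Let $(a,\nu,p)$ be near $(a^0,\nu^0,p^0)$, let all $r_i$ be positive, and let $\vr=\max_ir_i$ be small. The spectral subspace of $D(a,r,\nu,p)$ for $[0,\La]$ has an orthonormal frame, smooth in the tuning variables, in which $-\Delta$ has the matrix
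\begin{equation}\label{eq:eff}
M=\begin{bmatrix}A+\sum_i\nu_ir_i^2U_iU_i^T&-(\nu_ir_iU_i)_{i=1}^m\\[2pt]
-\big((\nu_ir_iU_i)_{i=1}^m\big)^T&\diag(\nu_1,\dots,\nu_m)\end{bmatrix}
+\begin{bmatrix}O(\vr^{7/2})&O(\vr^{5/2})\\ O(\vr^{5/2})&O(\vr^{3/2})\end{bmatrix}.
\end{equation}
The first derivatives of the remainder in the tuning variables satisfy the same bounds. No separation between the $\nu_i$ and the eigenvalues of $A$ is required.
\end{proposition}

\begin{proof}
We extend $u_k$ to a function $\w u_k$ equal to $u_k(x,0)(1-y/r_i)$ in the $i$th passage and to zero in the rooms. Let $\chi_i$ be equal to $y/r_i^2$ in the $i$th passage, to $1/r_i$ in the $i$th room, and to zero elsewhere. The $\chi_i$ have disjoint supports. Since the passage has area $\nu_ir_i^4+O(r_i^6)$, we have
\begin{equation}\label{eq:gram}
\begin{aligned}
(\w u_k,\w u_l)&=\delta_{kl}+O(\vr^4),&\quad \E(\w u_k,\w u_l)&=A_{kl}+\textstyle\sum_i\nu_ir_i^2U_{ik}U_{il}+O(\vr^4),\\
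(\w u_k,\chi_i)&=O(\vr^3),& \E(\w u_k,\chi_i)&=-\nu_ir_iU_{ik}+O(\vr^3),\\
(\chi_i,\chi_i)&=1+O(\vr^2),& \E(\chi_i,\chi_i)&=\nu_i+O(\vr^2).
\end{aligned}
\end{equation}

We now estimate the residuals of these functions. Put $L=|\log\vr|^{1/2}$ and let $\|f\|_{H^1}=1$. Denote by $f_i^-$ and $f_i^+$ the averages of $f$ over the bottom and the top of the $i$th straight passage, and by $\bar f_i$ its average over the room. On a fixed smooth domain, the average over a boundary segment of small length $l$ is bounded by $C|\log l|^{1/2}$ times the $H^1$ norm. We apply this in $D(a)$ and, after rescaling and subtracting the mean, in the room. This gives
\[
|f_i^-|+|f_i^+-\bar f_i|\lesssim|\log r_i|^{1/2}.
\]
The integral of $|\nabla f|$ over the fillets is $O(r_i^3)$. Hence
\[
\E(\chi_i,f)=\nu_ir_i(f_i^+-f_i^-)+O(r_i),\qquad(\chi_i,f)=r_i\bar f_i+O(r_i),
\]
and consequently
\begin{equation}\label{eq:res1}
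\E(\chi_i,f)=\nu_i(\chi_i,f)+O(\vr L).
\end{equation}
In the $i$th passage, $\nabla\w u_k=-r_iU_{ik}\nabla\chi_i+O(1)$. Using the equation of $u_k$ in $D(a)$ and \eqref{eq:res1}, we obtain
\begin{equation}\label{eq:res2}
\E(\w u_k,f)=\sum_lA_{kl}(\w u_l,f)-\sum_i\nu_ir_iU_{ik}(\chi_i,f)+O(\vr^2L).
\end{equation}

Let $\Pi$ be the spectral projection for $[0,\La]$ and $\Pi^\perp=I-\Pi$. If $z<\La$ stays away from $\La$, then $\E(f,f)-z(f,f)\gtrsim\|f\|_{H^1}^2$ on the range of $\Pi^\perp$. Testing \eqref{eq:res1} with $\Pi^\perp\chi_i$ gives the first of the bounds
\begin{equation}\label{eq:proj}
\|\Pi^\perp\chi_i\|_{H^1}\lesssim\vr L,\qquad\|\Pi^\perp\w u_k\|_{H^1}\lesssim\vr^2L.
\end{equation}
For the second, we rotate the frame so that $A$ is diagonal at the given $a$, test \eqref{eq:res2} with $\Pi^\perp\w u_k$, and use the first bound.

By Neumann bracketing and \eqref{eq:poinc}, there are at most $N+1+m$ eigenvalues below $\La+c$, for some fixed $c>0$. Thus the functions $\Pi\w u_k$ and $\Pi\chi_i$ form a basis of the range of $\Pi$. Let $G$ and $E$ be their Gram matrices for $(\cdot,\cdot)$ and $\E$. The ranges of $\Pi$ and $\Pi^\perp$ are orthogonal for both forms. By \eqref{eq:proj}, the matrices $G$ and $E$ are therefore given by \eqref{eq:gram} up to errors of the block form
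\begin{equation}\label{eq:pattern}
L^2\begin{bmatrix}O(\vr^4)&O(\vr^3)\\O(\vr^3)&O(\vr^2)\end{bmatrix}.
\end{equation}
Such errors are preserved under multiplication by bounded matrices whose off-diagonal blocks are $O(\vr)$. Hence $M=G^{-1/2}EG^{-1/2}$ satisfies \eqref{eq:eff} with the remainder \eqref{eq:pattern}. In particular, the spectrum stays uniformly away from $\La$.

It remains to estimate the derivatives. The pull-backs of $\w u_k$ and $\chi_i$ have uniformly bounded tuning derivatives in $H^1$, of every order. In $D(a)$ this follows from \eqref{eq:unif} and the smoothness of $u_k$. In a passage the gradients are $O(r_i^{-2})$ on a set of area $O(r_i^4)$, and in a room the functions are constants of size $O(r_i^{-1})$. Together with the bounds for $\Pi$ and for the forms, this shows that every entry $e$ of the remainder is uniformly bounded in $C^k$, for each $k$, on cubes of fixed size in the tuning variables. The interpolation inequality
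\[
\|e\|_{C^1}\lesssim\|e\|_{C^0}^{1-1/k}\|e\|_{C^k}^{1/k},
\]
with $k=9$, and \eqref{eq:pattern} complete the proof.
\end{proof}

\begin{remark}
If we drop the remainder and eliminate the resonator components from the eigenvalue equation of $M$, we obtain
\begin{equation}\label{eq:beta}
\Big(A-z+\sum_ir_i^2\beta(z,\nu_i)U_iU_i^T\Big)v=0,\qquad\beta(z,\nu)=\frac{\nu z}{z-\nu}.
\end{equation}
This is the Galerkin form of the impedance condition $\p_nu+\sum_ir_i^2\beta(z,\nu_i)\,u\,\delta_{p_i}=0$, which plays here the role of the effective boundary condition in \cite{ALZ}.
\end{remark}

\subsection{Spectral analysis of vanishing resonators}
We call a resonator \emph{virtual} if $r_i=0$. The \emph{extended spectrum} of a configuration consists of the eigenvalues of $D(a,r,\nu,p)$ and the frequencies of its virtual resonators, listed increasingly with multiplicity.

\begin{lemma}\label{lem:cont}
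Each extended eigenvalue is a continuous function of the configuration. Where it is simple, it is differentiable in the tuning variables, and its first derivatives are continuous functions of the configuration.
\end{lemma}
\begin{proof}
Near a given configuration, we include its resonators of positive size, with their parameters, in the smooth family $D(a)$. We apply Proposition \ref{prop:eff}, with $\La$ large, to those remaining resonators whose sizes have become positive. This proves continuity. A simple extended eigenvalue is locally separated from the others. At each nearby configuration it is either a virtual frequency or a simple eigenvalue of the domain, so its second tuning derivatives are uniformly bounded by Section \ref{sec:geom}. Uniform convergence and a uniform $C^2$ bound imply convergence of the first derivatives.
\end{proof}

We apply this to the family $\ga(t)+a\cdot h(t)$ of Lemma \ref{lem:tune}, with $\ga$ smooth in $t$. We extend the family slightly beyond $[0,1]$ and treat $t$ as one more smooth parameter, which is not used for tuning. The resonators are placed on an interval
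\begin{equation}\label{eq:site}
I=(\theta_1,2\theta_1),
\end{equation}
where $\theta_1$ is so small that, for all small $a$, these domains coincide with $\{y<0\}$ in the disc of radius $4\theta_1$, and the parametrizations equal $\ga^0$ for $|\theta|\le4\theta_1$. A continuous curve of configurations with small positive sizes then defines a path. We parametrize the modified arc over $0<\theta<3\theta_1$, keeping the old parametrization near both ends. This arc has length $O(\theta_1+\sum_ir_i)$. The new path is therefore arbitrarily close to $\ga$ in $\X$ when $\theta_1$, $\sup_t|a|$ and $\sup_t\sum_ir_i$ are small.

\begin{lemma}\label{lem:real}
Let $t\mapsto(a,r,\nu,p)(t)$ be a continuous curve of configurations. Suppose that its first $n'$ positive extended eigenvalues are simple and independent of $t$, and that their differentials in the tuning variables are linearly independent. Then there are arbitrarily close continuous curves with all $r_i>0$ and with the same first $n'$ positive eigenvalues. They define paths pinned at these values.
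\end{lemma}
\begin{proof}
Replace each $r_i(t)$ by $r_i(t)+\kappa$, with $\kappa>0$ small. By Lemma \ref{lem:cont} we may apply Lemma \ref{lem:ift}, with $b$ the increment of the tuning variables. The differentials remain independent. The tuning variables move only the arc parametrized by $J$, so \eqref{eq:had} shows that the resulting path is $n'$-regular.
\end{proof}

\begin{lemma}\label{lem:insert}
If $X\in\F(\Oo,\La)$ and $x\in(0,\La]\setminus X$, then $X\cup\{x\}\in\F(\Oo,\La)$.
\end{lemma}
\begin{proof}
Take a path as in \eqref{eq:F}, smooth in $t$, and add one virtual resonator of frequency $x$. The variables $a$ control the eigenvalues in $X$, and $\nu$ controls $x$. Now apply Lemmas \ref{lem:real} and \ref{lem:cont}.
\end{proof}

\section{Construction of the isospectral families}\label{sec:main}
We first use resonators of high frequency to make any finite number of eigenvalues simple and independently adjustable. We then use resonators at resonance to make a bounded part of the spectrum constant in $t$. An iteration of these two steps gives Theorem \ref{thm:main}.

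\subsection{Separation and control away from resonance}
\begin{proposition}\label{prop:sep}
Let $0\le n\le j$, and let $\ga$ be a $j$-regular path pinned at a set $X$ with $|X|=n$. Then $\ga$ can be approximated by $(j+1)$-regular paths pinned at $X$. Any given finite number of eigenvalues can be kept uniformly as close as we wish to those of $\ga$.
\end{proposition}
\begin{proof}
We may assume that $\ga$ is smooth in $t$. We take $h_1,\dots,h_n$ from Lemma \ref{lem:tune}, and $I$ as in \eqref{eq:site}. Choose $\nu_*$ such that $\nu_*-1$ exceeds $\la_{j+2}$ and all the eigenvalues to be kept, for every $t$.

For $t\in[0,1]$, normalized eigenfunctions $\varphi,\psi$ of $\la_{j+1}(\ga(t))$, and a unit vector $c\in\R^{j+1}$, consider on $I\times(\nu_*,\nu_*+1)$ the function
\begin{equation}\label{eq:poles}
g(p,\nu)=\sum_{k=1}^jc_k\beta(\la_k,\nu)u_k(p,0)^2+c_{j+1}\beta(\la_{j+1},\nu)\varphi(p,0)\psi(p,0).
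\end{equation}
The rational functions $\beta(\la_k,\cdot)$ have distinct poles, and none of the products of traces vanishes identically on $I$. Hence $g\not\equiv0$. The set of data $(t,\varphi,\psi,c)$ is compact. We can thus choose finitely many points $(p_i,\nu_i)$, $1\le i\le m$, such that no function \eqref{eq:poles} vanishes at all of them. After a small displacement, the $p_i$ are distinct.

We attach resonators with these positions and frequencies, and with sizes $r_i=\vr e^{s_i}$. For $s=0$ and small $\vr$, Lemmas \ref{lem:ift} and \ref{lem:cont} give a correction $a(t)$ which restores the values in $X$ and tends to zero with $\vr$. The first $j$ positive eigenvalues remain simple. We claim that, for small $\vr$ and all $t$,
\begin{equation}\label{eq:rank}
\begin{gathered}
d\la_1,\dots,d\la_j,\ \Hh[\varphi,\psi]\ \text{ are linearly independent in the variables }s\\
\text{for all nonzero eigenfunctions }\varphi,\psi\text{ of }\la_{j+1}.
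\end{gathered}
\end{equation}
To see this, we use Proposition \ref{prop:eff} locally in $t$. Let $(v,\xi)$ be a unit eigenvector of $M$ with eigenvalue $z\le\nu_*-\frac12$. The last $m$ rows of \eqref{eq:eff} give
\[
\xi_i=\frac{\vr\,\nu_i}{\nu_i-z}\,U_i\cdot v+O(\vr^{5/2}).
\]
For two such vectors with the same eigenvalue, differentiating \eqref{eq:eff} yields
\begin{equation}\label{eq:ds}
(v,\xi)^T\,\p_{s_i}M\,(v',\xi')=2\vr^2\beta(z,\nu_i)(U_i\cdot v)(U_i\cdot v')+O(\vr^{7/2}).
\end{equation}
Suppose that \eqref{eq:rank} fails along a sequence $\vr\to0$. We normalize the eigenfunctions and the coefficients of the linear relation, and pass to a subsequence along which $t$, the coefficients and the eigenvectors converge. The vectors $v$ tend to unit eigenvectors of $A$ for the corresponding eigenvalues. Dividing the relation by $2\vr^2$ and using \eqref{eq:had} and \eqref{eq:ds}, we obtain a function \eqref{eq:poles} that vanishes at every $(p_i,\nu_i)$. This contradiction proves the claim.

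Now fix $\vr$. For small $s$, the implicit function theorem gives a smooth $a(t,s)$ that keeps the values in $X$ fixed, and \eqref{eq:rank} persists by compactness. Consider the resulting family with parameters $(t,s)$. For fixed $t$, the tangent space of the graph of $a(t,\cdot)$ is the common kernel of $d\la_1,\dots,d\la_n$. By \eqref{eq:rank}, no covector $\Hh[\varphi,\psi]$ vanishes on this space.

Let $Z_k$ be the set of $(t,s)$ at which $\la_{j+1}$ has multiplicity exactly $k\ge2$. Near a point of $Z_k$, this group of eigenvalues is represented by a smooth symmetric $k\times k$ matrix $B$, and the nearby points of $Z_k$ satisfy
\[
B_{11}-B_{22}=0,\qquad B_{12}=0.
\]
A nonzero traceless quadratic form in two variables is a product of two nonzero real linear forms. Hence, at the given point, every non-trivial combination of $d(B_{11}-B_{22})$ and $dB_{12}$ has the form $\Hh[\varphi,\psi]$, and is nonzero. It follows that $\bigcup_kZ_k$ is covered by countably many submanifolds of codimension two in $\R^{1+m}$. Its projection to the $s$-space $\R^m$ has measure zero.

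Choose a small $s$ outside this projection. Then $\la_{j+1}$ is simple for every $t$, and \eqref{eq:rank} with $\varphi=\psi$ shows that the path is $(j+1)$-regular. The approximation statements follow by taking $\theta_1$, $\vr$ and $s$ small, in this order.
\end{proof}

\subsection{Exchange of modes at resonance}
\begin{proposition}\label{prop:pin}
Let $\La<\La'$ and $X\in\F(\Oo,\La)$. Then there is a finite set $Y\subset(\La,\La']\setminus X$ such that $X\cup Y\in\F(\Oo,\La')$.
\end{proposition}
\begin{proof}
Let $n=|X|$, and let $\ga\in\Oo$ be a path as in \eqref{eq:F}. If $\la_n\ge\La'$, we take $Y=\emptyset$. Otherwise, choose $N>n$ such that $\la_{N+1}>\La'+1$ along $\ga$. By repeated use of Proposition \ref{prop:sep}, followed by Lemma \ref{lem:tune}, we may assume in addition that $\ga$ is $N$-regular and smooth in $t$.

Write $\la(t)=(\la_j(\ga(t)))_{j=1}^N$. Using \eqref{eq:tune}, we replace $a$ by the coordinates $\ell\in\R^N$. We thus have a smooth family $D(t,\ell)$, defined for $\ell$ near $\la(t)$, whose first $N$ positive eigenvalues are $\ell_1,\dots,\ell_N$. Fix a small interval $I$ as in \eqref{eq:site}. We divide the rest of the proof into three parts.

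\medskip
\noindent\textbf{A single exchange.}
Fix $t_*\in[0,1]$ and $n<j\le N$. Choose $p$ in the middle third of $I$, and the sign of $u_j$, so that $u_j(p,0)<0$ for the domain $D(t_*,\la(t_*))$. We attach one resonator at $p$ and work near the resonant point
\[
(t,\ell,\nu,r)=(t_*,\la(t_*),\la_j(t_*),0).
\]
We apply Proposition \ref{prop:eff} with the frame of eigenfunctions $u_0,\dots,u_N$ and a cut-off level between $\la_N$ and $\la_{N+1}$. Since $\p_r=r^{-1}\p_s$, the matrix $M$ extends to $r=0$ as a $C^1$ function of $(t,\ell,\nu,r)$. There it equals $\diag(0,\ell_1,\dots,\ell_N,\nu)$, and the derivative of the remainder vanishes.

At the resonant point, $M$ has exactly one multiple eigenvalue, which is double. Let $z_k$, for $1\le k\le N$ and $k\ne j$, be the simple eigenvalues of $M$ near $\ell_k$. We project the coordinate vectors of $u_j$ and of the resonator onto the spectral subspace of the remaining pair and orthonormalize them. Let $B$ be the symmetric $2\times2$ matrix of $M$ in this basis. Both $z_k$ and $B$ are smooth functions of $M$. For $r=0$ we have $z_k=\ell_k$ and $B=\diag(\ell_j,\nu)$. At the resonant point, $dB$ is the corresponding block of $dM$, so that
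\[
\p_rB_{12}=-\nu\,u_j(p,0)>0.
\]
By the inverse function theorem, the map
\begin{equation}\label{eq:chart}
(t,\ell,\nu,r)\longmapsto\big(t,(z_k)_{k\ne j},B\big)
\end{equation}
is a $C^1$ diffeomorphism from a neighborhood of the resonant point in $\{r\ge0\}$ onto a neighborhood of its image in $\{B_{12}\ge0\}$.

Let $\alpha\ne\alpha'$ be close to $\la_j(t_*)$. The matrices
\[
B(\vartheta)=\begin{bmatrix}\alpha\cos^2\vartheta+\alpha'\sin^2\vartheta&|\alpha-\alpha'|\sin\vartheta\cos\vartheta\\
|\alpha-\alpha'|\sin\vartheta\cos\vartheta&\alpha\sin^2\vartheta+\alpha'\cos^2\vartheta\end{bmatrix},\qquad0\le\vartheta\le\frac\pi2,
\]
all have the eigenvalues $\alpha$ and $\alpha'$. Let $\vartheta$ run from $0$ to $\pi/2$ while $t$ runs through any short interval near $t_*$, and keep each $z_k$ at a fixed value near $\la_k(t_*)$. The preimage under \eqref{eq:chart} is a continuous curve of configurations with
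\begin{equation}\label{eq:swap}
(\ell_j,\nu,r)=(\alpha,\alpha',0)\ \text{ at the start},\qquad(\ell_j,\nu,r)=(\alpha',\alpha,0)\ \text{ at the end}.
\end{equation}
Its first $N+1$ positive extended eigenvalues are simple and constant. Their differentials in the tuning variables $(\ell,\nu,s)$ are independent. For $r>0$ this holds because \eqref{eq:chart} is a diffeomorphism and $B$ has distinct eigenvalues. For $r=0$ the variables $(\ell,\nu)$ suffice.

By compactness, finitely many charts \eqref{eq:chart} serve for all $t_*$ and $j$. Hence the exchange is possible on every sufficiently short time interval, provided that the prescribed values are close enough to the corresponding components of $\la(t)$ there. As their distance tends to zero, so do $r$ and $|\ell-\la(t)|$, uniformly.

\medskip
\noindent\textbf{Motion through a fixed grid.}
For small $d>0$, put
\[
\Gamma=d\mathbb Z\cap\big[\min_t\la_{n+1}(t)-d,\ \max_t\la_N(t)\big].
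\]
We take $d$ so small that $\Gamma$ lies above $\La$ and above $X$, and that distinct components of $\la(t)$ always differ by more than $10d$. Choose a fine partition $0=t_0<\dots<t_P=1$ such that each $\la_j$ varies by less than $d$ on each of its intervals. For $j>n$, let $\ell_j^k\in\Gamma$ be $\la_j(t_k)$ rounded down to $d\mathbb Z$. For $j\le n$, let $\ell_j^k$ be the $j$th element of $X$. Then $\ell_j^{k+1}-\ell_j^k\in\{0,\pm d\}$.

At $t=0$ we take the domain $D(0,\ell^0)$, together with one virtual resonator for each point of $\Gamma$ that is not a component of $\ell^0$. Thus each point of $\Gamma$ is occupied exactly once, by a component of $\ell$ or by a virtual frequency.

During $[t_k,t_{k+1}]$ we change $\ell^k$ into $\ell^{k+1}$, one component at a time. Suppose that $\ell_j$ has to move from $\alpha$ to $\alpha'=\alpha\pm d$. The other components are far from $\alpha'$, so this point is the frequency of a virtual resonator. On a first subinterval of time, we keep $\ell$ and all frequencies constant and move the positions, preserving their order. We bring this resonator to the point $p$ of a suitable chart \eqref{eq:chart}, and push those on its left and right close to the corresponding ends of $I$. On a second subinterval we perform the exchange \eqref{eq:swap}. For small $d$, the disc of radius $10r$ about $(p,0)$ avoids the other positions. Afterwards all resonators are virtual again, and each point of $\Gamma$ is again occupied exactly once. Whenever no exchange is due, we keep $\ell$ and the resonators constant.

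\medskip
\noindent\textbf{Realization by domains.}
We have obtained a continuous curve of configurations over $[0,1]$. Its extended spectrum consists of $0$, the set $X$, the grid $\Gamma$, and higher eigenvalues of the domain. The latter exceed $\La'+\frac12$ for small $d$, by Lemma \ref{lem:cont}. Put $Y=\Gamma\cap(0,\La']$. The extended eigenvalues in $(0,\La']$ are then simple and form the fixed set $X\cup Y$. Their differentials in the tuning variables are independent, by the first part and because each virtual frequency is itself a tuning variable.

At most one resonator has positive size at any time, and both this size and $|\ell-\la(t)|$ tend to zero with $d$. Hence, for small $\theta_1$ and $d$, Lemma \ref{lem:real} gives a path in $\Oo$ pinned at $X\cup Y$. By Lemma \ref{lem:cont}, it can be chosen so that its next eigenvalue exceeds $\La'$ for all $t$.
\end{proof}

\subsection{Prescription of the whole spectrum}
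To pass to the limit we use the following theorem of Lewis \cite{Lewis}, see also \cite{KZ}: \emph{if $D$ is a bounded planar Jordan domain, then the restrictions of functions in $C^\infty(\R^2)$ are dense in $H^1(D)$.} By a partition of unity, this remains true when $D$ has finitely many smooth holes. We may therefore take $V\subset C^\infty(\R^2)$ in \eqref{eq:minmax}. On a fixed such $V$, both quadratic forms change little when the domain changes by a set of small area. For these domains $D$ and uniformly bounded domains $D'$, it follows that
\begin{equation}\label{eq:usc}
\limsup\la_j(D')\le\la_j(D)\qquad\text{as }|D'\triangle D|\to0.
\end{equation}
For the domains $D$ of a path this holds uniformly in $t$, since their first $j+1$ eigenfunctions have uniformly bounded $C^1$ extensions. We also recall that if Jordan curves converge uniformly to a rectifiable Jordan curve, then their interiors converge in measure. Indeed, the winding numbers converge off the limit curve, which has area zero.

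\begin{theorem}\label{thm:main}
Let $\Omega_t$, $t\in[0,1]$, be a smooth family of bounded connected $C^\infty$ domains in $\R^2$, with a marked point on the outer boundary depending smoothly on $t$. Let $\delta>0$. There are $\La_0>0$ and a non-increasing function $\varepsilon:(\La_0,\infty)\to(0,\infty)$ with the following property. For every sequence $S=\{0=\mu_0<\mu_1<\cdots\}$ tending to infinity and satisfying
\begin{equation}\label{eq:dense}
\dist(\la,S)\le\varepsilon(\la)\qquad\text{for all }\la>\La_0,
\end{equation}
there are bounded connected domains $D_t$, $t\in[0,1]$, such that:
\begin{enumerate}[(i)]
\item $D_t$ agrees with $\Omega_t$ outside the disc of radius $\delta$ about the marked point and has the same holes. Their perimeters differ by less than $\delta$.
\item The outer boundary of $D_t$ is a rectifiable Jordan curve, of class $C^\infty$ except at the marked point. It has a parametrization depending continuously on $t$ in $W^{1,1}(\T)\cap C^\infty(\T\setminus\{0\})$.
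\item The Neumann Laplacian of $D_t$ has compact resolvent, and $\la_j(D_t)=\mu_j$ for all $j\ge0$ and $t\in[0,1]$.
\end{enumerate}
\end{theorem}

\begin{proof}
We normalize the family as in Section \ref{sec:setup}. Fix $0<\La_0<\min_t\la_1(\ga^0(t))$ and put $\La_m=\La_0+m$.

For a path $\ga$ and $m\ge1$, we call an open ball in $\X$ with center $\ga$ \emph{$m$-small} if its radius is at most $1/m$ and every $\ga'$ in its closure satisfies, for all $t$:
\begin{enumerate}[(a)]
\item $\ga'(t,\theta)\ne\ga'(t,\theta')$ if $\dist(\theta,\theta')\ge1/m$, and $\p_\theta\ga'(t,\theta)\ne0$ if $\dist(\theta,0)\ge1/m$;
\item if $\ga'(t)$ is a Jordan curve, then $\la_j(\ga'(t))\le\la_j(\ga(t))+1/m$ for $j\le m$.
\end{enumerate}
By compactness and \eqref{eq:usc}, every sufficiently small ball about a path is $m$-small.

\medskip
\noindent\textbf{Choice of the function $\varepsilon$.}
We build a tree, independent of $S$, with finitely many nodes at each level. A node of level $m$ is a pair $(\Oo,Q)$, where $\Oo$ is an open ball about a path and $Q$ is a compact subset of $\F(\Oo,\La_m)$. The root is $(\Oo_0,\{\emptyset\})$. Here $\Oo_0$ is a ball about $\ga^0$, so small that the elements of its closure map $J$ into the disc of radius $2\theta_0$ and satisfy the perimeter bound in (i).

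Given a node $(\Oo,Q)$ of level $m$, let $Q^+$ consist of the elements of $Q$ and of all sets $X\cup\{x\}$ with
\begin{equation}\label{eq:allowed}
X\in Q,\qquad0<x\le\La_m,\qquad\dist(x,X\cup\{0\})\ge\frac1{m+1}.
\end{equation}
The set $Q^+$ is compact, and $Q^+\subset\F(\Oo,\La_m)$ by Lemma \ref{lem:insert}. For each $X\in Q^+$, Proposition \ref{prop:pin} gives a finite set $Y_X\subset(\La_m,\La_{m+1}]\setminus X$ and a path in $\Oo$ which is pinned at $X\cup Y_X$ and whose next eigenvalue exceeds $\La_{m+1}$. Let $\Oo_X$ be an $(m+1)$-small ball about this path, with closure in $\Oo$.

Choose $0<\eta_X<1/(m+1)$ smaller than half of all distances between points of $\{0\}\cup X\cup Y_X$. Let $Q_X$ be the compact family of sets obtained by moving each point of $X\cup Y_X$ by at most $\eta_X$. Since $\F(\Oo_X,\La_{m+1})$ is open, we may decrease $\eta_X$ so that it contains $Q_X$. Finitely many of the $\eta_X$-neighborhoods of the sets $X$, in the maximum norm, cover $Q^+$. The corresponding pairs $(\Oo_X,Q_X)$ are the children of $(\Oo,Q)$.

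For $\La_m<\la\le\La_{m+1}$, we define $\varepsilon(\la)$ as the smallest of the finitely many numbers $\eta_X$ belonging to nodes of levels $1,\dots,m+1$.

\medskip
\noindent\textbf{Choice of a branch.}
Let $S$ satisfy \eqref{eq:dense}. We choose nodes $(\Oo_m,Q_m)$, each a child of the preceding one, and increasing finite sets $X_m\in Q_m$ contained in $S$. We start with the root and $X_0=\emptyset$.

Given $X_m$, let $x$ be the least positive element of $S\setminus X_m$. Put $X_m^+=X_m\cup\{x\}$ if $X_m$ and $x$ satisfy \eqref{eq:allowed}, and $X_m^+=X_m$ otherwise. There is a child $(\Oo_X,Q_X)$ such that $X_m^+$ is within $\eta_X$ of $X$, and we take it as $(\Oo_{m+1},Q_{m+1})$. By \eqref{eq:dense}, each point of $Y_X$ is within $\eta_X$ of a point of $S$. Adding one such point for each element of $Y_X$ to $X_m^+$ gives $X_{m+1}\in Q_{m+1}$.

We have $\bigcup_mX_m=S\setminus\{0\}$. Otherwise the least omitted point would be the candidate $x$ for all large $m$. Being isolated in $S$, it would eventually satisfy \eqref{eq:allowed}. The center $\ga_m$ of $\Oo_m$ is pinned at a set within $1/m$ of $X_m$, and hence
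\begin{equation}\label{eq:limit}
\lim_{m\to\infty}\la_j(\ga_m(t))=\mu_j\qquad\text{for all }j\text{ and }t.
\end{equation}

\medskip
\noindent\textbf{Passage to the limit.}
By completeness, $\ga_m$ converges to some $\ga_\infty\in\bigcap_m\overline{\Oo_m}$. By (a), each $\ga_\infty(t)$ is injective and is an immersion away from $\theta=0$. Let $D_t$ be the domain with this outer boundary and the holes of $\Omega_t$. Properties (i) and (ii) follow from the definitions of $\X$ and $\Oo_0$.

By (b) and \eqref{eq:limit}, we have $\la_j(D_t)\le\mu_j$. The reverse inequality follows from \eqref{eq:limit} and \eqref{eq:usc}, applied with $D=D_t$. Thus the min-max values of $D_t$ are the $\mu_j$. They tend to infinity, so the resolvent is compact and (iii) holds.
\end{proof}

Sequences satisfying \eqref{eq:dense} exist, since $\varepsilon$ is bounded below on bounded intervals. We obtain the following consequences.

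\begin{corollary}\label{cor:def}
There is a continuous family $D_t$, $t\in[0,1]$, of pairwise non-congruent rectifiable Jordan domains, each smooth except at one boundary point, whose Neumann spectrum is discrete and independent of $t$. The domains $D_0$ and $D_1$ are not Dirichlet isospectral.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:main} to the discs of radius $1+t$, with $\delta$ small. More than half of the length of $\p D_t$ lies on a circle of radius $1+t$, so no two of the domains are congruent. The areas of $D_0$ and $D_1$ differ, and Weyl's law for the Dirichlet Laplacian holds on every bounded open set.
\end{proof}\begin{corollary}\label{cor:seq}
There is a positive non-increasing function $\varepsilon_*$ with the following property. Every sequence $S=\{0=\mu_0<\mu_1<\cdots\}$ which tends to infinity and satisfies $\dist(\la,S)\le\varepsilon_*(\la)$ for all sufficiently large $\la$ is the Neumann spectrum of a bounded Jordan domain, and indeed of a family as in Corollary \ref{cor:def}.
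\end{corollary}
\begin{proof}
Let $\varepsilon_*$ be the function $\varepsilon$ from the preceding proof. For small $\kappa>0$ and all $\la>\La_0$,
\[
\dist(\la,\kappa S)=\kappa\dist(\la/\kappa,S)\le\kappa\,\varepsilon_*(\la/\kappa)\le\varepsilon_*(\la).
\]
We realize $\kappa S$ and dilate the domains by the factor $\kappa^{1/2}$.
\end{proof}

\begin{remark}\label{rem:nec}
Some density assumption is necessary. For any domain $D$ and nonzero $\zeta\in C_c^\infty(D)$, the function $f=\zeta e^{i\sqrt\la\,x}$ satisfies $\|(\Delta+\la)f\|\le C(1+\sqrt\la)\|f\|$. Hence every Neumann spectrum $S$ obeys $\dist(\la,S)=O(\sqrt\la)$ as $\la\to\infty$.
\end{remark}

\section{Concluding remarks and open questions}\label{sec:end}
We have shown that one singular boundary point is enough to remove the spectral rigidity of the planar Neumann problem. Two extensions are immediate. First, the products $D_t\times(0,1)^{k}$ give non-trivial isospectral deformations of bounded Euclidean domains in every dimension $k+2$. Second, we may apply Theorem \ref{thm:main} to finitely many constant families, with one sequence $S$ satisfying all of their conditions \eqref{eq:dense}. Thus any finite collection of smooth planar domains can be made Neumann isospectral by arbitrarily small local modifications. In this class, the spectrum determines neither the area, nor the perimeter, nor the number of holes. This does not contradict Weyl's law, which is known to fail for the Neumann problem on irregular domains \cite{NS}.

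Several questions remain open. The function $\varepsilon_*$ is obtained by compactness and is not explicit, so a gap remains between Corollary \ref{cor:seq} and the necessary condition of Remark \ref{rem:nec}. Our deformations are continuous in $t$, and we do not claim that they are differentiable. Finally, the construction needs arbitrarily small resonators of a fixed frequency. These are available neither for the Dirichlet condition nor under a uniform Lipschitz bound on the boundary. Our argument therefore does not decide the deformation question in those settings, and in particular it leaves open Sarnak's conjecture for smooth domains.

\end{document}
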